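\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\H}{\mathrm{H}}
\newcommand{\Ld}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ma}{\mathsf{a}}
\newcommand{\mb}{\mathsf{b}}
\newcommand{\mg}{\mathsf{g}}
\newcommand{\mM}{\mathsf{M}}
\newcommand{\mP}{\mathsf{P}}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

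\begin{document}

\title[The Miles-Howard threshold for the hydrostatic equations]{The Miles-Howard threshold for the hydrostatic Euler-Boussinesq equations:\\ well-posedness, hydrostatic limit and sharpness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q31, 35Q35, 35Q86, 35R25}
\keywords{Inviscid primitive equations, stratified fluids, Richardson number, hydrostatic limit}

\begin{abstract}
We prove that the hydrostatic Euler-Boussinesq equations in a two- or three-dimensional periodic channel are locally well-posed in Sobolev spaces, with a loss of one derivative, for all sufficiently regular data whose Richardson number is everywhere larger than $1/4$. Under the same condition we justify the hydrostatic limit, with an error quadratic in the aspect ratio. The proof rests on an energy estimate for the half-order time integral of the solution along particle paths. The condition is sharp. For one fixed shear layer, the hydrostatic limit fails at every constant Richardson number in $(0,1/4)$, and norm inflation occurs at every constant Richardson number in $(0,1/4]$.
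\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\in\{1,2\}$ and $\Sigma=\T^d\times(-1,1)$, with coordinates $(x,z)$. An inviscid stratified fluid in a layer of aspect ratio $\eps$ is described by its density $\varrho$, its velocity $U=(u,v)\in\R^d\times\R$ and its pressure $p$. With $D=\partial_t+U\cdot\nabla$, the rescaled Euler-Boussinesq equations are
\begin{equation}\label{EB}\tag{EB$_\eps$}
\begin{aligned}
D\varrho&=0,\\
Du+\ff u^\perp+\nabla_xp&=0,\\
\eps^2Dv+\partial_zp+\varrho&=0,\\
\dv U&=0,\qquad v_{\mid z=\pm1}=0.
\end{aligned}
\end{equation}
Here $u^\perp=(-u_2,u_1)$, and the Coriolis parameter $\ff\in\R$ is fixed, with $\ff=0$ if $d=1$. We allow $\eps\in[0,1]$. The system (EB$_0$) is the \emph{hydrostatic Euler-Boussinesq system}, or inviscid primitive equations. In it, $v=-\int_{-1}^z\dv_xu$ is one derivative less regular than $u$. This raises two questions for data of finite regularity.
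\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} For which data is (EB$_0$) well-posed?
\item\label{Q2} For which data do the solutions of \eqref{EB} converge to those of (EB$_0$) as $\eps\to0$?
\end{enumerate}

By the theorem of Miles and Howard \cite{Miles,Howard}, a steady shear flow has no growing mode if its Richardson number $-\partial_z\varrho/|\partial_zu|^2$ is everywhere at least $1/4$. Bianchini, Coti Zelati and Ertzbischoff \cite{BCZE} found stably stratified shear flows of small Richardson number near which both well-posedness and the limit fail. They left open the existence of a positive theory in finite regularity, and conjectured that the Miles-Howard condition governs it. We show that $1/4$ is the exact threshold for \ref{Q1} and \ref{Q2}.

\subsection{Main results}
A velocity field is called \emph{admissible} if it satisfies the last line of \eqref{EB}. All initial velocities are assumed admissible. We write
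\[
\Phi=(\varrho,u,\eps v),\qquad Q_T=(0,T)\times\Sigma.
\]
The index $s$ is an integer, and ``smooth'' means $C^\infty$ up to the boundary. For $\mu>0$, the strict Miles-Howard condition is the pointwise inequality
\begin{equation}\label{MH}\tag{MH$_\mu$}
-\partial_z\varrho-\tfrac14|\partial_zu|^2\ge\mu .
\end{equation}
The first result is a Cauchy theory which is uniform in $\eps$ and includes $\eps=0$.

\begin{Thm}\label{thm:WP}
For all $M,\mu>0$ there is $T>0$ with the following property. Let $\eps\in[0,1]$ and $s\ge12$, and let $\Phi_0\in\H^s(\Sigma)$ satisfy \eqref{MH} and $\|\Phi_0\|_{\H^{12}}\le M$. Then \eqref{EB} has a solution on $[0,T]$ with initial value $\Phi_0$, unique in the class $(\varrho,U)\in\W^{4,\infty}(Q_T)$. It satisfies $(\mathrm{MH}_{\mu/2})$ and
\begin{equation}\label{eq:bound}
\sup_{[0,T]}\|(\Phi,\partial_z\varrho,\partial_zu)\|_{\H^{s-1}}+\|(\varrho,U)\|_{\W^{s-4,\infty}(Q_T)}\le C .
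\end{equation}
Two such solutions with the same $\eps$ satisfy
\begin{equation}\label{eq:Lip}
\sup_{[0,T]}\|\Phi-\Phi^\flat\|_{\H^{s-7}}\le C\|\Phi_0-\Phi_0^\flat\|_{\H^{s-6}} .
\end{equation}
The constant $C$ depends only on $s,M,\mu$ and a bound for the $\H^s$ norms of the data.
\end{Thm}

Since $T$ does not depend on $s$, the hydrostatic system is well-posed in $C^\infty$ in Hadamard's sense on the open set defined by the strict Miles-Howard condition. No smallness or closeness to a shear flow is required, and the density need not be constant on the walls. The second result answers \ref{Q2}.

\begin{Thm}\label{thm:limit}
Let $(\varrho^\eps,U^\eps)$ and $(\varrho^0,U^0)$ denote solutions of \eqref{EB}, $0<\eps\le1$, and of $(\mathrm{EB}_0)$. Set
\[
\delta_k=\big\|\big(\varrho^\eps-\varrho^0,\,u^\eps-u^0,\,\eps(v^\eps-v^0)\big)_{\mid t=0}\big\|_{\H^k}+\eps^2 .
\]
The estimate
\begin{equation}\label{eq:rate}
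\sup_{[0,T]}\Big(\|(\varrho^\eps-\varrho^0,u^\eps-u^0)\|_{\H^{k-1}}+\|v^\eps-v^0\|_{\H^{k-2}}\Big)\le C\delta_k
\end{equation}
holds, with $C$ independent of $\eps$, in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Both solutions are given by Theorem \ref{thm:WP}, and $k=s-6$.
\item $T>0$ is arbitrary, $(\varrho^0,U^0)$ is smooth and satisfies \eqref{MH} on $[0,T]$, $k\ge12$, and the data for \eqref{EB} are smooth with $\delta_k$ small enough. In this case the existence of $(\varrho^\eps,U^\eps)$ on $[0,T]$ is part of the conclusion.
\end{enumerate}
\end{Thm}

The third result shows that neither the constant $1/4$ nor the strictness of the inequality can be relaxed. It concerns the steady states
\begin{equation}\label{eq:profile}
(\varrho,u,v)=(\rho_*(z),U_*(z),0),\qquad U_*(z)=\tanh(\beta z),\qquad \rho_*'=-J|U_*'|^2,
\end{equation}
whose Richardson number is the constant $J$.

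\begin{Thm}\label{thm:sharp}
Let $d=1$. There is $\beta>0$, independent of $J$, such that the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $0<J<1/4$. There are $m>0$ and $0<\eps_n\to0$ such that, for all $s,k\in\N$ and all large $n$, $(\mathrm{EB}_{\eps_n})$ has a smooth solution on $[0,t_n]$, with $t_n=O(\eps_n|\log\eps_n|)$, satisfying
\[
\|(\varrho_n,u_n,v_n)(0)-(\rho_*,U_*,0)\|_{\H^s}\le\eps_n^k,\qquad\|\varrho_n(t_n)-\rho_*\|_{\Ld^2}\ge m .
\]
\item Let $0<J\le1/4$, $s\in\N$ and $a>0$. There are smooth solutions of $(\mathrm{EB}_0)$ on $[0,t_n]$, with $t_n\to0$, such that
\[
\|(\varrho_n,u_n,v_n)(0)-(\rho_*,U_*,0)\|_{\H^s}\to0,\qquad\|\varrho_n(t_n)\|_{\H^a}\to\infty .
\]
The same is true for $(\mathrm{EB}_{\eps_n})$, along some sequence $0<\eps_n\to0$.
\end{enumerate}
\end{Thm}

\begin{Rem}
The family \eqref{eq:profile} is the one used in \cite{BCZE}, where $J$ must be close to $0$. Part (i) extends \cite[Theorem 1.1]{BCZE} to all $J<1/4$. Part (ii) replaces the failure of H\"older continuity in \cite[Theorem 1.2]{BCZE} by norm inflation in every $\H^a$ (we do not localize it in space), and reaches a flow that satisfies the non-strict Miles-Howard criterion. For $J>1/4$, both (i) and (ii) are false by Theorems \ref{thm:WP} and \ref{thm:limit}.
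\end{Rem}

\begin{Rem}
We do not claim that the index $12$, or the number of derivatives lost in \eqref{eq:bound}--\eqref{eq:rate}, is optimal. Nor do we claim that every flow with Richardson number below $1/4$ is unstable. We do not decide whether (i) holds at $J=1/4$.
\end{Rem}

\subsection{Main difficulties and context}

\subsubsection*{Cauchy theory}
The system (EB$_0$) is locally solvable for analytic data \cite{KTVZ}. For constant density it is in general ill-posed in Sobolev spaces \cite{Renardy,HKN,ILT}, but it is well-posed when $d=1$ and the velocity profile is convex \cite{Brenier,MW}. For stable stratification, the Sobolev theories known to us use a regularization, such as thickness diffusivity \cite{BD} or viscosity \cite{LWD}. The inviscid problem is stated as open in \cite{BCZE,Fradin}; see also the survey \cite{BE}. The obstacle is the term $\int\partial^\alpha v\,\partial_zu\cdot\partial^\alpha u$ in the energy estimate, which contains one derivative too many however large the Richardson number is. Even at a state of rest, in a doubly periodic setting, the second Picard iterate loses a derivative \cite{LD}.

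\subsubsection*{Hydrostatic limit}
For homogeneous flows with convex profile, the limit is justified in \cite{Grenier1,MW}. For stratified flows without regularization, existence times uniform in $\eps$ were obtained for perturbations of size $O(\eps)$ of a state of rest \cite{DLS}, or of a shear flow with shear $O(\eps)$ \cite{Fradin}. Theorems \ref{thm:WP} and \ref{thm:limit} allow shear and perturbations of order one. They are the counterpart of the theorem of Han-Kwan and Rousset \cite{HKR} on the quasineutral limit under Penrose's condition, as anticipated in \cite{BCZE}.

\subsubsection*{The Miles-Howard condition}
Howard's proof \cite{Howard} divides the stream function of a normal mode $\e^{ik(x-ct)}$ by $(U_*-c)^{1/2}$. In this form it needs a steady parallel background. For the linearization at shear flows close to Couette, an energy that is coercive above the threshold $1/4$ was built from Fourier multipliers in \cite{BCZD}. We need an estimate around general unsteady flows.

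\subsection{Strategy of the proof and organization of the paper}
Since $ik(U_*-c)$ is the symbol of $D$, Howard's substitution amounts to applying $D^{-1/2}$. This operator makes sense for any flow: it is the Abel integral $I$ along particle paths. In Section \ref{sec:linear} we apply it to the linearized equations in Lagrangian coordinates, and expand its commutator with the metric. The first term of the expansion cancels the bad term above. The second lowers the coefficient $-\partial_z\varrho$ of the potential energy by $\frac14|\partial_zu|^2$. The result is an estimate for the Abel integral of the perturbation with no loss of derivatives.

In Section \ref{sec:nonlinear} we apply this estimate to horizontal derivatives, and recover vertical derivatives from the transport equations for the vorticity and for $\partial_z\varrho$. This proves Theorems \ref{thm:WP} and \ref{thm:limit}.

Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}. The growing mode comes from a sign change of the dispersion function on the imaginary axis, so $J$ need not be small. The nonlinear steps follow Grenier \cite{Grenier1,Grenier2}, as in \cite{BCZE}, and M\'etivier \cite{Metivier}, as in \cite{HKN}.

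Throughout, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $\Ld^2(\Sigma)$, and $\|f\|_{\H^k}=\sum_{|\alpha|\le k}\|\partial^\alpha f\|$.

\section{A Miles-Howard estimate around unsteady flows}\label{sec:linear}

\subsection{The Abel integral along particle paths}
For a function of $t\in[0,T]$, let
\[
If(t)=\frac1{\sqrt\pi}\int_0^t\frac{f(\tau)}{\sqrt{t-\tau}}\dd\tau .
\]
Then $I^2f=\int_0^tf$, and for Lipschitz $f$,
\begin{equation}\label{eq:Idt}
I\partial_tf=\partial_tIf-(\pi t)^{-1/2}f(0).
\end{equation}
In this section primes denote time derivatives. We use the fractional Leibniz rule in the following exact form.

\begin{Lem}\label{lem:comm}
Let $b\in\W^{1,\infty}(0,T)$ and $f\in\Ld^1(0,T)$. Then $I(bf)=b\,If+V_bIf$, where
\[
V_bh(t)=\int_0^tk_b(t,\tau)h(\tau)\dd\tau,\qquad
k_b(t,\tau)=-\int_0^1(1-\lambda)\,b'\big(\tau+\lambda(t-\tau)\big)\frac{\dd\lambda}{\pi\sqrt{\lambda(1-\lambda)}} .
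\]
If $b\in\W^{2,\infty}$, respectively $b\in\W^{3,\infty}$, then
\begin{align}
V_bh&=-\tfrac12b'\,I^2h-\int_0^t\partial_\tau k_b\,I^2h\dd\tau,\label{eq:V1}\\
\partial_tV_bh&=-\tfrac12b'h-\tfrac18b''\,I^2h-\int_0^t\partial_\tau\partial_tk_b\,I^2h\dd\tau.\label{eq:V2}
\end{align}
\end{Lem}

\begin{proof}
Both sides of the first identity are continuous in $f\in\Ld^1$, and $I(\Ld^1)$ contains the polynomials. We may therefore take $f=I\phi$. By Fubini's theorem,
\[
I(bI\phi)(t)=\int_0^tm(t,\tau)\phi(\tau)\dd\tau,\qquad m(t,\tau)=\int_0^1b\big(\tau+\lambda(t-\tau)\big)\frac{\dd\lambda}{\pi\sqrt{\lambda(1-\lambda)}} .
\]
Now integrate by parts, using $\phi=\partial_\tau If$, $m(t,t)=b(t)$ and $k_b=-\partial_\tau m$.

The means of $1-\lambda$ and $\lambda(1-\lambda)$ under the above probability measure are $1/2$ and $1/8$. Hence $k_b(t,t)=-b'(t)/2$ and $(\partial_tk_b)(t,t)=-b''(t)/8$. Integrating by parts with $h=\partial_\tau I^2h$ gives \eqref{eq:V1} and \eqref{eq:V2}.
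\end{proof}

Note that the derivatives of $k_b$ of order $j$ are bounded by $\|b^{(j+1)}\|_{\Ld^\infty}$.

For the rest of this section we fix a background $(\varrho,U)$, with $U$ admissible, such that
\begin{equation}\label{eq:background}
D\varrho=0,\qquad T+\|(\varrho,U)\|_{\W^{4,\infty}(Q_T)}\le K,\qquad\text{\eqref{MH} holds in }Q_T .
\end{equation}
Implicit constants depend only on $K$ and $\mu$. Let $\eta(t,y)$ be the flow of $U$. It preserves volume and each wall. With $e_z$ the vertical unit vector, set
\[
A=\nabla_y\eta,\qquad\ma=A^Te_z,\qquad\mb=A^{-1}e_z .
\]
We identify a function $f$ with $f\circ\eta$. This preserves $\Ld^2$ norms, turns $D$ into $\partial_t$, and gives $\nabla_y=A^T\nabla$ and $\partial_z=\mb\cdot\nabla_y$. Since $A'=(\nabla U)A$, the matrices $A^{\pm1}$ have four bounded time derivatives. From now on $I$ acts at fixed $y$, componentwise, and
\[
[f]_t=\sup_{0\le\tau\le t}\|If(\tau)\| .
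\]

\begin{Lem}\label{lem:weak}
Let $f$ be bounded on $Q_T$, and Lipschitz in \textup{(c)} and \textup{(d)}. Then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $[f]_t\le2\sqrt t\,\sup_{[0,t]}\|f\|$;
\item $[bf]_t\lesssim\|(b,Db)\|_{\Ld^\infty}[f]_t$;
\item $\|f(t)\|\le\|f(0)\|+2\sqrt t\,[Df]_t$ and $[f]_t\lesssim\|f(0)\|+\int_0^t[Df]_\tau\dd\tau$;
\item $[f]_t\lesssim[\partial_zf]_t+[I^2\nabla f]_t$ if $f$ vanishes at $z=-1$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (a) is immediate, (b) follows from Lemma \ref{lem:comm}, and (c) from $f=f(0)+I(IDf)$. In (d), $If$ vanishes at $z=-1$, so $\|If\|\lesssim\|\partial_zIf\|$. By Lemma \ref{lem:comm},
\[
\partial_zIf=\mb\cdot I\nabla_yf=I\partial_zf-V_{\mb}\cdot I\nabla_yf .
\]
By \eqref{eq:V1}, the last term has norm $\lesssim[I^2\nabla_yf]_t$. Finally $I^2\nabla_yf=A^TI^2\nabla f-I^2(A'^TI^2\nabla f)$, and (b) applies.
\end{proof}

\subsection{The linearized equations}
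Consider, for $\eps\in[0,1]$ and admissible $\dot U=(\dot u,\dot v)$, the system
\begin{equation}\label{eq:lin}
\begin{aligned}
D\dot\varrho+\dot U\cdot\nabla\varrho&=F_0,\\
D\dot u+\dot U\cdot\nabla u+\nabla_x\dot p&=F_1,\\
\eps^2(D\dot v+\dot U\cdot\nabla v)+\partial_z\dot p+\dot\varrho&=\eps F_2 .
\end{aligned}
\end{equation}
Dots denote perturbations. We write $\dot\Phi=(\dot\varrho,\dot u,\eps\dot v)$ and $F=(F_0,F_1,F_2)$.

\begin{Prop}\label{prop:lin}
Assume \eqref{eq:background}. If $(\dot\varrho,\dot U)$ is a Lipschitz solution of \eqref{eq:lin} with bounded $F$, then
\[
[\dot\Phi]_t+[I^2\dot v]_t\lesssim\|\dot\Phi(0)\|+\int_0^t[F]_\tau\dd\tau,\qquad0\le t\le T .
\]
\end{Prop}

\begin{proof}
\emph{Step 1: Lagrangian form.} Let $\mM=\operatorname{diag}(1,\dots,1,\eps^2)$ and
\[
Y=A^{-1}\dot U,\qquad\mg=A^T\mM A,\qquad\Omega=A^T\mM A'-A'^T\mM A .
\]
The matrix $\Omega$ is skew-symmetric. By Piola's identity $\dv_yY=0$, and $Y$ is tangent to the walls. We have $D\dot U+\dot U\cdot\nabla U=AY'+2A'Y$ and $2A^T\mM A'=\mg'+\Omega$. Multiplying the momentum equations by $A^T$, we obtain
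\begin{equation}\label{eq:lag}
(\mg Y)'+\Omega Y+\dot\varrho\,\ma+\nabla_y\dot p=A^T(F_1,\eps F_2),\qquad\dot\varrho'+Y\cdot\nabla_y\varrho_0=F_0,
\end{equation}
where $\varrho_0(y)=\varrho(0,y)$. The new unknowns are
\[
W=IY,\qquad\xi=I^2W,\qquad AW=(w_h,w_z),\qquad A\xi=(\xi_h,\zeta),
\]
with $w_h,\xi_h\in\R^d$. They vanish at $t=0$. The field $W$ is divergence-free in $y$, tangent to the walls, and absolutely continuous in time by \eqref{eq:Idt}. Set
\[
X(t)=\sup_{[0,t]}\|(w_h,\eps w_z,\xi)\|,\qquad R(t)=\|\dot\Phi(0)\|+\int_0^t\big([F]_\tau+X(\tau)\big)\dd\tau .
\]
We will prove that $X\lesssim R$.

\smallskip
\emph{Step 2: Remainders.} Call $r$ a \emph{remainder} if $r(0)=0$ and $\int_0^t\|r'\|\lesssim R(t)$ for all $t$, and write $\equiv$ for equality up to a remainder. A remainder satisfies $\|r\|\lesssim R$. It stays a remainder after multiplication by a bounded coefficient with bounded time derivative. Although $X$ does not control $W$, a vector-valued remainder obeys
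\begin{equation}\label{eq:rem}
\Big|\int_0^t\langle r,W\rangle\Big|=\Big|\langle r,\xi\rangle(t)-\int_0^t\langle r',\xi\rangle\Big|\lesssim X(t)R(t).
\end{equation}
Since $(A\xi)'=AW+A'\xi$, both $\xi_h$ and $\eps\zeta$ are remainders. So is $\int_0^tk(t,\tau)h(\tau)\dd\tau$, whenever $k$ and $\partial_tk$ are bounded and $\|h(\tau)\|\lesssim X(\tau)+R(\tau)+[F]_\tau$.

\smallskip
\emph{Step 3: The equation for $W$.} Integrating the density equation and applying $I$ gives
\begin{equation}\label{eq:Irho}
I\dot\varrho=-\xi\cdot\nabla_y\varrho_0+2\sqrt{t/\pi}\,\dot\varrho(0)+I^2(IF_0)\equiv-\xi\cdot\nabla_y\varrho_0 .
\end{equation}
By Lemma \ref{lem:comm} and Step 2,
\begin{align*}
\partial_tI(\mg Y)&=(\mg W)'+\partial_tV_{\mg}W\equiv\mg W'+\tfrac12\mg'W-\tfrac18\mg''\xi,\\
I(\Omega Y)&\equiv\Omega W-\tfrac12\Omega'\xi,\\
I(\dot\varrho\,\ma)&\equiv-(\xi\cdot\nabla_y\varrho_0)\,\ma,\\
I\big(A^T(F_1,\eps F_2)\big)&\equiv A^T(IF_1,\eps IF_2).
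\end{align*}
The first two lines use four time derivatives of $A$. The initial term in \eqref{eq:Idt} is $(\pi t)^{-1/2}\mM\dot U(0)$. As $A(0)$ is the identity, multiplying this term by $A^T$ changes it by a remainder. Applying $I$ to \eqref{eq:lag} therefore yields
\begin{equation}\label{eq:W}
\mg W'+\tfrac12\mg'W+\Omega W+\mP\xi+\nabla_yI\dot p\equiv A^T(f_1,\eps f_2),
\end{equation}
where $(f_1,f_2)=I(F_1,F_2)+(\pi t)^{-1/2}(\dot u,\eps\dot v)(0)$ and
\[
\mP=-\tfrac18\mg''-\tfrac12\Omega'-\ma\,(\nabla_y\varrho_0)^T .
\]
The matrices $\mP$ and $\mP'$ are bounded. Only one entry of $\mP$ will matter. From $A\mb=e_z$ and $A'\mb=\partial_zU$ we get
\[
\mb\cdot\mg''\mb=2\,\partial_zU\cdot\mM\partial_zU+2\,(A''\mb)\cdot\mM e_z=2|\partial_zu|^2+O(\eps^2).
\]
Moreover $\Omega'$ is skew-symmetric, $\ma\cdot\mb=1$ and $\mb\cdot\nabla_y\varrho_0=\partial_z\varrho$. Hence
\begin{equation}\label{eq:key}
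\mb\cdot\mP\mb=-\partial_z\varrho-\tfrac14|\partial_zu|^2+O(\eps^2)\ge\mu-C\eps^2 .
\end{equation}

\smallskip
\emph{Step 4: Energy estimate.} Pair \eqref{eq:W} with $W$ and integrate in time. The pressure and $\Omega W$ contribute nothing. The first two terms give $\frac12\langle\mg W,W\rangle=\frac12\|(w_h,\eps w_z)\|^2$. The right-hand side gives $\int_0^t\langle(f_1,f_2),(w_h,\eps w_z)\rangle=O(XR)$, and the remainders give $O(XR)$ by \eqref{eq:rem}. For the term $\mP\xi$, observe that
\[
\xi=\zeta\mb+A^{-1}(\xi_h,0)\equiv\zeta\mb,\qquad W=\zeta'\mb-(\ma'\cdot\xi)\mb+A^{-1}(w_h,0).
\]
Thus $\|W-\zeta'\mb\|\lesssim X$. Since $\int_0^tX^2\le X(t)R(t)$, it follows that
\[
\int_0^t\langle\mP\xi,W\rangle=\int_0^t\big\langle(\mb\cdot\mP\mb)\zeta,\zeta'\big\rangle+O(XR)=\tfrac12\big\langle(\mb\cdot\mP\mb)\zeta,\zeta\big\rangle(t)+O(XR).
\]
Using \eqref{eq:key} and $\|(\xi_h,\eps\zeta)\|\lesssim R$, we find $X^2\lesssim XR+R^2$, so $X\lesssim R$. By Gr\"onwall's lemma,
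\[
X(t)+R(t)\lesssim\|\dot\Phi(0)\|+\int_0^t[F]_\tau\dd\tau .
\]
Finally, $I\dot U=AW+V_AW$, and $\|V_AW\|\lesssim X$ by \eqref{eq:V1}. This bounds $I\dot u$ and $\eps I\dot v$. It also bounds $I^3\dot v$, because $I^2w_z=\zeta-I^2(\ma'\cdot\xi)$. The bound for $I\dot\varrho$ follows from \eqref{eq:Irho}.
\end{proof}

\section{Well-posedness and the hydrostatic limit}\label{sec:nonlinear}

\subsection{Vorticity and elliptic estimates}
Define the horizontal and vertical vorticities
\[
\omega=\partial_zu-\eps^2\nabla_xv,\qquad\varpi=\partial_1u_2-\partial_2u_1,
\]
with $\varpi=0$ if $d=1$. Solutions of \eqref{EB} satisfy
\begin{equation}\label{eq:vort}
\begin{aligned}
D\partial_z\varrho&=-\partial_zu\cdot\nabla_x\varrho+\partial_z\varrho\,\dv_xu,\\
D\omega_i&=\partial_i\varrho-\partial_zu\cdot\nabla_xu_i+\omega_i\dv_xu+\eps^2\partial_iu\cdot\nabla_xv-\ff\,\partial_zu_i^\perp,\\
D\varpi&=-(\varpi+\ff)\dv_xu-\partial_1v\,\partial_zu_2+\partial_2v\,\partial_zu_1\qquad(d=2),
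\end{aligned}
\end{equation}
and $\frac{\mathrm d}{\mathrm dt}\int_\Sigma u=-\ff\int_\Sigma u^\perp$. The first two right-hand sides are polynomials of degree two in $\nabla\Phi$, with coefficients bounded uniformly in $\eps$. The third also involves $\nabla_xv$, so we measure $\varpi$ with one derivative less. For $s\ge2$, set
\[
S_s(\Phi)=\|(\varrho,\partial_z\varrho,\omega)\|_{\H^{s-1}}+\|\varpi\|_{\H^{s-2}}+\Big|\int_\Sigma u\Big| .
\]

\begin{Lem}\label{lem:divcurl}
If $U$ is admissible and $s\ge2$, then, uniformly in $\eps\in[0,1]$,
\[
\|(\Phi,\partial_z\varrho,\partial_zu)\|_{\H^{s-1}}+\|v\|_{\H^{s-2}}\lesssim S_s(\Phi)\lesssim\|\Phi\|_{\H^s}.
\]
\end{Lem}

\begin{proof}
The second inequality is clear. Integration by parts gives $\langle\partial_zu,\nabla_xv\rangle=-\|\dv_xu\|^2$, so
\[
\|\omega\|^2=\|\partial_zu\|^2+2\eps^2\|\dv_xu\|^2+\eps^4\|\nabla_xv\|^2 .
\]
Applied to horizontal derivatives, this bounds $\partial_x^\alpha\partial_zu$ and $\eps\partial_x^\alpha\dv_xu$ for $|\alpha|\le s-1$. The identity $\partial_z^2u=\partial_z\omega-\eps^2\nabla_x\dv_xu$ and induction on the number of vertical derivatives then give $\|\partial_zu\|_{\H^{s-1}}\lesssim\|\omega\|_{\H^{s-1}}$.

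The vertical average of $u$ is divergence-free on $\T^d$, and its curl is the vertical average of $\varpi$. Its $\H^{s-1}$ norm is therefore $\lesssim S_s$, and Poincar\'e's inequality in $z$ bounds $u$. The bounds on $v$ and $\eps v$ follow from $v=-\int_{-1}^z\dv_xu$.
\end{proof}

\begin{Lem}\label{lem:time}
Let $s\ge5$. If a smooth solution of \eqref{EB} satisfies $S_s(\Phi)\le K_0$ on $[0,T]$, then $\|(\varrho,U)\|_{\W^{s-4,\infty}(Q_T)}\le C(s,K_0)$.
\end{Lem}

\begin{proof}
We show by induction that $S_{s-j}(\partial_t^j\Phi)\le C$ for $j\le s-4$. Suppose this holds up to some $j\le s-5$. By Lemma \ref{lem:divcurl}, for $i\le j$, the functions $\partial_t^i(\Phi,\partial_z\varrho,\omega)$ are bounded in $\H^{s-1-j}$, and $\partial_t^i(v,\varpi)$ in $\H^{s-2-j}$. Apply $\partial_t^j$ to $D\varrho=0$ and to \eqref{eq:vort}. Since $\H^k(\Sigma)$ is an algebra for $k\ge2$, this bounds $\partial_t^{j+1}(\varrho,\partial_z\varrho,\omega)$ in $\H^{s-2-j}$ and $\partial_t^{j+1}\varpi$ in $\H^{s-3-j}$. The equation for $\int_\Sigma u$ completes the induction. Hence $\partial_t^j(\varrho,U)$ is bounded in $\H^{s-2-j}\subset\W^{s-4-j,\infty}$.
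\end{proof}

\subsection{The main nonlinear estimate}
We compare a solution $(\varrho,U)$ of \eqref{EB} with a \emph{reference flow} $(\varrho^\flat,U^\flat)$. By this we mean a solution of \eqref{EB}, for the same $\eps$, with a force $G$ on the right of the equation for $u$. Dots now denote differences: $\dot\Phi=\Phi-\Phi^\flat$, and so on. The zero reference flow will give the a priori bound. Let
\[
k_s=\max\{4,\lfloor(s+3)/2\rfloor\}.
\]

\begin{Prop}\label{prop:main}
Let $s\ge2$ and $\eps\in[0,1]$. Assume that $(\varrho,U)\in\W^{s+2,\infty}(Q_T)$ satisfies \eqref{MH}, that $G\in\Ld^\infty(0,T;\W^{s,\infty})$, and that
\[
T+\|(\varrho,U)\|_{\W^{k_s,\infty}(Q_T)}+\|(\varrho^\flat,U^\flat)\|_{\W^{s+2,\infty}(Q_T)}\le K .
\]
Then, for $0\le t\le T$,
\[
S_s(\dot\Phi(t))\le S_s(\dot\Phi(0))+C(s,K,\mu)\sqrt t\;E,\qquad E=\|\dot\Phi(0)\|_{\H^s}+\sup_{[0,T]}\|G\|_{\H^s}.
\]
\end{Prop}

\begin{proof}
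Call \emph{controlled} the functions $\partial^\alpha\dot\Phi$ with $|\alpha|\le s$ and $\partial^\alpha\dot v$ with $|\alpha|\le s-1$, where $\partial^\alpha$ is a space derivative. Let $N(t)$ be the sum of $[f]_t$ over all controlled $f$, and let
\[
\mathcal R(t)=E+\int_0^tN(\tau)\dd\tau .
\]
We will show that $N\lesssim\mathcal R$. Call \emph{good} any linear combination, with bounded constant coefficients, of
\begin{itemize}
\item controlled functions;
\item products of a controlled function and a derivative of $(\varrho^\flat,U^\flat)$ of order at most $s+1$;
\item products of two controlled functions whose orders add up to at most $s+1$.
\end{itemize}
In the last case one factor has order at most $k_s-1$, so this factor and its material derivative are bounded. By Lemma \ref{lem:weak}(b), every good $f$ satisfies $[f]_t\lesssim N(t)$.

\smallskip
\emph{Step 1: Horizontal derivatives.} Subtract the two systems and apply $\partial_x^\alpha$, with $|\alpha|\le s$. The difference of the transport terms is
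\[
U\cdot\nabla\Phi-U^\flat\cdot\nabla\Phi^\flat=\dot U\cdot\nabla\dot\Phi+U^\flat\cdot\nabla\dot\Phi+\dot U\cdot\nabla\Phi^\flat .
\]
In its Leibniz expansion, only the terms containing $\nabla\partial_x^\alpha\dot\Phi$ or $\partial_x^\alpha\dot U$ can fail to be good. Hence
\[
\partial_x^\alpha\big(U\cdot\nabla\Phi-U^\flat\cdot\nabla\Phi^\flat\big)=U\cdot\nabla\partial_x^\alpha\dot\Phi+\partial_x^\alpha\dot U\cdot\nabla\Phi+\text{good}.
\]
The Coriolis term is good, and $\partial_x^\alpha\dot U$ is admissible. So $\partial_x^\alpha(\dot\varrho,\dot U)$ solves \eqref{eq:lin} with $F=\text{good}-(0,\partial_x^\alpha G,0)$. Proposition \ref{prop:lin} gives
\begin{equation}\label{eq:tan}
[\partial_x^\alpha\dot\Phi]_t+[I^2\partial_x^\alpha\dot v]_t\lesssim\mathcal R(t),\qquad|\alpha|\le s .
\end{equation}

\smallskip
\emph{Step 2: Transported quantities.} Let either $f\in\{\varrho,\partial_z\varrho,\omega\}$ and $|\alpha|\le s-1$, or $f=\varpi$ and $|\alpha|\le s-2$. Let $q=Df$ be the right-hand side given by \eqref{eq:vort}, with $q=0$ for $f=\varrho$. Let $q^\flat$ be its analogue for the reference flow, which also contains first derivatives of $G$. Then
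\[
D\partial^\alpha\dot f=\partial^\alpha(q-q^\flat)-\partial^\alpha(\dot U\cdot\nabla f^\flat)-\sum_{0<\gamma\le\alpha}\binom\alpha\gamma\partial^\gamma(\dot U+U^\flat)\cdot\nabla\partial^{\alpha-\gamma}\dot f .
\]
On the right, $\dot\Phi$ carries at most $s$ derivatives, $\dot v$ without a factor $\eps$ carries at most $s-1$, and each product has total order at most $s+1$. The right-hand side is thus good, up to derivatives of $G$ of order at most $s$. So $[D\partial^\alpha\dot f]_t\lesssim N(t)+E$, and Lemma \ref{lem:weak}(c) gives
\begin{equation}\label{eq:transp}
[\partial^\alpha\dot f]_t\lesssim\mathcal R(t),\qquad\|\partial^\alpha\dot f(t)\|\le\|\partial^\alpha\dot f(0)\|+C\sqrt t\,\big(N(t)+E\big).
\end{equation}

\smallskip
\emph{Step 3: Vertical derivatives.} We have
\[
\partial_z\dot\Phi=\big(\partial_z\dot\varrho,\ \dot\omega+\eps\nabla_x(\eps\dot v),\ -\eps\dv_x\dot u\big).
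\]
By \eqref{eq:tan}, \eqref{eq:transp} and induction on the number of vertical derivatives, $[\partial^\alpha\dot\Phi]_t\lesssim\mathcal R(t)$ for all $|\alpha|\le s$.

\smallskip
\emph{Step 4: The vertical velocity.} Let $|\alpha|\le s-1$. If $\partial^\alpha$ contains $\partial_z$, then $\partial^\alpha\dot v$ is a derivative of $-\dv_x\dot u$, and Step 3 applies. Otherwise $\partial^\alpha\dot v$ vanishes on the walls. Lemma \ref{lem:weak}(d) and \eqref{eq:tan} then give
\[
[\partial_x^\alpha\dot v]_t\lesssim[\partial_x^\alpha\dv_x\dot u]_t+[I^2\nabla_x\partial_x^\alpha\dot v]_t\lesssim\mathcal R(t).
\]

Thus $N\lesssim\mathcal R$, and $N\lesssim E$ by Gr\"onwall's lemma. The result follows from the second inequality in \eqref{eq:transp} and from $\frac{\mathrm d}{\mathrm dt}|\int_\Sigma\dot u|\le|\int_\Sigma G|$.
\end{proof}

\subsection{Proof of Theorems \ref{thm:WP} and \ref{thm:limit}}
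We use the classical local theory at fixed $\eps>0$, which is the same as for the Euler equations \cite{Temam}. Smooth data give a unique smooth solution of \eqref{EB}, and this solution can be continued as long as $\|(\varrho,U)(t)\|_{\W^{1,\infty}}$ stays bounded.

\begin{proof}[Proof of Theorem \ref{thm:WP}]
\emph{Step 1: Uniform bounds.} Let $\eps>0$, and take smooth data satisfying $\|\Phi_0\|_{\H^{12}}\le2M$ and $(\mathrm{MH}_{3\mu/4})$. Then $S_{12}(\Phi_0)\le C_0M$. Let $T_*\le1$ be the supremum of the times up to which the solution exists, satisfies $(\mathrm{MH}_{\mu/2})$, and obeys $S_{12}(\Phi)\le C_0M+1$.

By Lemma \ref{lem:time}, $(\varrho,U)$ is bounded in $\W^{8,\infty}(Q_{T_*})$ in terms of $M$. In particular the solution extends beyond $T_*$. As $k_{12}=7$, Proposition \ref{prop:main} applies with the zero reference flow. For $t\le T_*$ we obtain
\[
S_{12}(\Phi(t))\le C_0M+C\sqrt t,\qquad-\partial_z\varrho-\tfrac14|\partial_zu|^2\ge\tfrac34\mu-Ct,
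\]
with $C=C(M,\mu)$. Hence $T_*\ge T$ for some $T=T(M,\mu)>0$.

For $s\ge13$ we have $k_s\le s-5$. So a bound for $S_{s-1}$ on $[0,T]$ gives one for $S_s$, by Lemma \ref{lem:time} and Proposition \ref{prop:main}. Induction on $s$ and Lemmas \ref{lem:divcurl} and \ref{lem:time} prove \eqref{eq:bound}.

\smallskip
\emph{Step 2: Existence.} If $\eps>0$, approximate $(\varrho_0,U_0)$ in $\H^s$ by smooth functions, apply the Leray projection to the velocities, and set $\eps_n=\eps$. If $\eps=0$, approximate $(\varrho_0,u_0)$ in $\H^s$ by smooth $(\varrho_0^n,u_0^n)$, and remove the gradient part of the vertical average of $u_0^n$. Then set $v_0^n=-\int_{-1}^z\dv_xu_0^n$, and choose $0<\eps_n\to0$ with $\eps_n\|v_0^n\|_{\H^s}\to0$.

In both cases Step 1 applies to $(\mathrm{EB}_{\eps_n})$ for large $n$. By the Arzel\`a-Ascoli theorem, a subsequence of the solutions converges in $C^7(\overline{Q_T})$. The pressure gradients converge as well, by the equations. The limit solves \eqref{EB} and inherits \eqref{eq:bound} and $(\mathrm{MH}_{\mu/2})$.

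\smallskip
\emph{Step 3: Uniqueness and stability.} Take the second solution as the reference flow, with $G=0$. Proposition \ref{prop:main} and Lemma \ref{lem:divcurl} give uniqueness when used at level $2$, and \eqref{eq:Lip} when used at level $s-6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Let $\pi^0=\int_{-1}^z(\partial_t+U^0\cdot\nabla)v^0\dd z'$. With the pressure $p^0-\eps^2\pi^0$, the hydrostatic solution is a reference flow for \eqref{EB} with force $G=-\eps^2\nabla_x\pi^0$. If $U^0\in\W^{k+2,\infty}(Q_T)$, then $\|G\|_{\W^{k,\infty}}\lesssim\eps^2$. Case (i) now follows from \eqref{eq:bound}, Proposition \ref{prop:main} and Lemma \ref{lem:divcurl}.

In case (ii), fix $c_0>0$ so small that $S_k(\dot\Phi)\le c_0$ implies $(\mathrm{MH}_{\mu/2})$ for $(\varrho^\eps,U^\eps)$. As long as $S_k(\dot\Phi)\le c_0$, Lemma \ref{lem:time} bounds this solution in $\W^{k-4,\infty}$, which suffices for Proposition \ref{prop:main} at level $k$. Hence $S_k(\dot\Phi)\le C\delta_k$. If $C\delta_k<c_0$, a continuity argument shows that the solution exists and satisfies this bound on all of $[0,T]$.
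\end{proof}

\section{Sharpness of the threshold}\label{sec:sharp}

In this section $d=1$, and primes denote derivatives of functions of one variable.

\subsection{Growing modes for every $J<1/4$}
For $\eps=1$, a perturbation of \eqref{eq:profile} with stream function $\varphi(z)\e^{i\kappa(x-ct)}$, $\Im c\neq0$, solves the linearized equations exactly when
\begin{equation}\label{eq:TG}
(U_*-c)^2(\varphi''-\kappa^2\varphi)-(U_*-c)U_*''\varphi=\rho_*'\varphi,\qquad\varphi(\pm1)=0 .
\end{equation}
This is the Taylor-Goldstein equation, and $\kappa=0$ is its hydrostatic version. We use the parametrization $J=\alpha(1-\alpha)$ of \cite{Friedlander,BCZE}, and Frobenius solutions at the critical layer as in \cite{Miles}.

\begin{Prop}\label{prop:mode}
There is $\beta>0$ such that, for every $J\in(0,1/4)$ and all sufficiently small $\kappa\ge0$, \eqref{eq:TG} has a nonzero solution with $\Im c>0$.
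\end{Prop}

\begin{proof}
In the variable $y=\tanh(\beta z)$, and with $g(y)=1-y^2$, the equation becomes
\begin{equation}\label{eq:TGy}
(g\varphi')'-\frac{g'}{y-c}\varphi+\frac{Jg}{(y-c)^2}\varphi-\frac{\kappa^2}{\beta^2g}\varphi=0,\qquad|y|\le y_*:=\tanh\beta .
\end{equation}

\emph{Step 1: Choice of $\beta$.} Let $c=\kappa=0$ and $J=\alpha(1-\alpha)$, with $0<\alpha<1$. Then $y^\alpha\psi$ solves \eqref{eq:TGy} for $y>0$ if
\[
(g\psi')'+\frac{2\alpha}yg\psi'+2(1-\alpha)\psi=0 .
\]
This equation has the even solution $\psi_\alpha=\sum_{n\text{ even}}a_ny^n$, where
\[
a_0=1,\qquad\frac{a_{n+2}}{a_n}=\frac{(n+1)(n+2\alpha)-2}{(n+2)(n+1+2\alpha)} .
\]
The ratio is negative for $n=0$. For $n\ge2$ it is positive and equals $1-2/n+O(n^{-2})$. Hence $a_n\le-c_\alpha/n$ for even $n\ge2$, with $c_\alpha>0$. So $\psi_\alpha$ decreases strictly from $1$ to $-\infty$ on $[0,1)$, and has exactly one zero $y_\alpha$ there.

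We claim that $y_\alpha<y_\gamma$ for $0<\alpha<\gamma<1$. Indeed,
\[
\big(y^{2\alpha}g\,(\psi_\alpha'\psi_\gamma-\psi_\gamma'\psi_\alpha)\big)'=-2(\gamma-\alpha)y^{2\alpha}\psi_\alpha\Big(\psi_\gamma-\frac{g\psi_\gamma'}y\Big).
\]
If $y_\gamma\le y_\alpha$, the right-hand side is negative on $(0,y_\gamma)$. Integrating gives $\psi_\gamma'\psi_\alpha>0$ at $y_\gamma$, which is false. This proves the claim.

Define $\beta$ by $\tanh\beta=y_{1/2}$. For $J\in(0,1/4)$, set $\nu=\sqrt{1/4-J}$ and $\alpha_\pm=\frac12\pm\nu$. By the claim,
\begin{equation}\label{eq:signs}
\psi_{\alpha_-}(y_*)<0<\psi_{\alpha_+}(y_*).
\end{equation}

\smallskip
\emph{Step 2: A real dispersion function.} Let $c=i\delta$ with $\delta>0$. Let $\varphi$ solve \eqref{eq:TGy} with $\varphi=0$ and $g\varphi'=1$ at $-y_*$, and set $\mathcal D(\delta,\kappa)=\varphi(y_*)$. The function $\mathcal D$ is continuous, and we seek a zero of it.

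The function $\tilde\varphi(y)=\overline{\varphi(-y)}$ also solves \eqref{eq:TGy}. The constant $g(\varphi'\tilde\varphi-\varphi\tilde\varphi')$ equals $\mathcal D$ at $y_*$ and $\overline{\mathcal D}$ at $-y_*$, so $\mathcal D$ is real. As $\delta\to\infty$, we have $\mathcal D(\delta,0)\to\int_{-y_*}^{y_*}\dd y/g>0$.

\smallskip
\emph{Step 3: The limit $\delta\to0$.} Let $\kappa=0$ and let $c$ be small. The point $y=c$ is a regular singular point with exponents $\alpha_\pm$, whose difference lies in $(0,1)$. The only other finite singular points are $\pm1$. So there are solutions
\[
\varphi_\pm=(y-c)^{\alpha_\pm}\chi_\pm(y,c),\qquad\chi_\pm(c,c)=1,
\]
with $\chi_\pm$ holomorphic in $(y,c)$ for $|y-c|<1-|c|$, and $\chi_\pm(\cdot,0)=\psi_{\alpha_\pm}$. For $c=i\delta$ and real $y$ we take $\arg(y-c)\in(-\pi,0)$. Since $g(\varphi_+'\varphi_--\varphi_-'\varphi_+)=2\nu g(c)$,
\[
\mathcal D(\delta,0)=\frac{\varphi_+(y_*)\varphi_-(-y_*)-\varphi_-(y_*)\varphi_+(-y_*)}{2\nu g(i\delta)} .
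\]
As $\delta\to0$, $\varphi_\pm(y_*)\to y_*^{\alpha_\pm}\psi_{\alpha_\pm}(y_*)$, and $\varphi_\pm(-y_*)$ tends to $\e^{-i\pi\alpha_\pm}$ times this limit. Therefore
\[
\lim_{\delta\to0}\mathcal D(\delta,0)=\frac{\sin\pi\nu}\nu\,y_*\,\psi_{\alpha_+}(y_*)\psi_{\alpha_-}(y_*)<0
\]
by \eqref{eq:signs}. So $\mathcal D(\cdot,0)$ changes sign, and by continuity so does $\mathcal D(\cdot,\kappa)$ for small $\kappa$.
\end{proof}

\subsection{Failure of the hydrostatic limit}\label{sec:fail}
We prove Theorem \ref{thm:sharp}(i), working first with $\eps=1$.

\subsubsection*{Step 1: Choice of the wavelength}
The perturbation $\Theta$ of density and vorticity solves $\partial_t\Theta=L\Theta+\mathcal Q(\Theta,\Theta)$, where $\mathcal Q$ is the transport nonlinearity and the perturbed stream function vanishes on the walls. On the Fourier mode $\e^{i\kappa x}$, $L$ acts as
\[
L_\kappa(\varrho,\omega)=i\kappa\big(-U_*\varrho+\rho_*'\varphi,\ -U_*\omega+U_*''\varphi+\varrho\big),\qquad\varphi''-\kappa^2\varphi=\omega,\quad\varphi(\pm1)=0 .
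\]
On each space $\H^l(-1,1)^2$, $L_\kappa$ is bounded, and is a compact perturbation of a multiplication operator with spectrum in $i\R$. Its spectrum off $i\R$ thus consists of eigenvalues $-i\kappa c$, with $c$ as in \eqref{eq:TG} and with smooth eigenfunctions.

Let $\Lambda(\kappa)=\Lambda(-\kappa)$ be the largest real part in the spectrum. An eigenmode with eigenvalue $\lambda\notin i\R$ satisfies the energy identity
\[
\Re\lambda\int\Big(|u|^2+|v|^2+\frac{|\varrho|^2}{|\rho_*'|}\Big)=-\Re\int U_*'v\bar u .
\]
Hence $\bar\Lambda=\sup_\kappa\Lambda(\kappa)$ is finite. It is positive by Proposition \ref{prop:mode}. Fix $\kappa>0$ with $\Lambda:=\Lambda(\kappa)>\bar\Lambda/2$, and an eigenpair $(\lambda,\Theta_{\rm e})$ of $L_\kappa$ with $\Re\lambda=\Lambda$. The density component $\rho_*'\varphi/(U_*-c)$ of $\Theta_{\rm e}$ is nonzero. Fix also $\Lambda_1\in(\bar\Lambda,2\Lambda)$. By the spectral radius formula,
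\begin{equation}\label{eq:semigroup}
\|\e^{tL_{j\kappa}}\|_{\H^l\to\H^l}\le C_{j,l}\,\e^{\Lambda_1t},\qquad j\in\Z,\ l\in\N,\ t\ge0 .
\end{equation}

\subsubsection*{Step 2: Grenier's scheme}
We use the horizontal period $2\pi/\kappa$. Let $\Theta_1=\Re(\e^{\lambda t+i\kappa x}\Theta_{\rm e})$, and for $j\ge2$ solve
\[
(\partial_t-L)\Theta_j=\sum_{0<i<j}\mathcal Q(\Theta_i,\Theta_{j-i}),\qquad\Theta_j(0)=0 .
\]
Each $\Theta_j$ has finitely many Fourier modes. So \eqref{eq:semigroup} and Duhamel's formula give $\|\Theta_j\|_{\H^l}\le C_{j,l}\e^{j\Lambda t}$. Put $\theta(t)=\delta\e^{\Lambda t}$, with $\delta>0$ small. While $\theta\le1$, the sum $\Theta_{\rm app}=\sum_{j\le N}\delta^j\Theta_j$ solves the equation up to $O(\theta^{N+1})$ in every $\H^l$.

Let $\Theta$ be the exact solution with data $\delta\Theta_1(0)$, and let $e(t)=\|\Theta-\Theta_{\rm app}\|_{\H^4\times\H^3}$. As long as $e\le1$ and $\|\Theta_{\rm app}\|_{\H^5\times\H^4}\le1$, the usual energy estimates for the two transport equations give
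\[
\frac{\mathrm de}{\mathrm dt}\le C_0e+C_N\theta^{N+1},
\]
with $C_0$ independent of $N$. Fix $N\ge1$ with $(N+1)\Lambda>C_0$, so that $e\le C\theta^{N+1}$. By continuity there is a small $\theta_0>0$, independent of $\delta$, such that $\Theta$ exists and equals $\delta\Theta_1+O(\theta^2)$ up to the time $\tau_\delta$ at which $\theta=\theta_0$. Decreasing $\theta_0$ if necessary, the coefficient of $\e^{i\kappa x}$ in the density at time $\tau_\delta$ has $\Ld^2$ norm at least some $m>0$ independent of $\delta$.

\subsubsection*{Step 3: Rescaling}
Let $\eps=\eps_n=\kappa/n$ and $\delta=\eps^{s+k+2}$. If $(\varrho,u,v)$ is the solution of Step 2, then $(\varrho,u,\eps^{-1}v)(t/\eps,x/\eps,z)$ is a $2\pi/n$-periodic solution of \eqref{EB}. Its initial distance to \eqref{eq:profile} in $\H^s$ is $O(\eps^{k+1})$. At time $t_n=\eps\tau_\delta=O(\eps|\log\eps|)$, the coefficient of $\e^{inx}$ in its density has norm at least $m$. This proves (i). It also gives $\|\varrho_n(t_n)\|_{\H^a}\gtrsim n^a$, which is the last assertion of (ii) for $J<1/4$.

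\subsection{Norm inflation for the hydrostatic system}
We prove Theorem \ref{thm:sharp}(ii). We may assume $a\le1$. Let first $J<1/4$, and let $(c_0,\varphi)$ be given by Proposition \ref{prop:mode} with $\kappa=0$.

\subsubsection*{Step 1: Isopycnal coordinates}
As in \cite{BD}, we label the level lines of the density by $r\in[-1,1]$. Given functions $h,\sigma$ of $(t,x,r)$, set
\[
Z=-1+\int_{-1}^rh,\qquad w_0=\int_{-1}^r\sigma,\qquad w=w_0-\frac12\int_{-1}^1hw_0\dd r,
\]
and consider
\begin{equation}\label{eq:iso}
\partial_th+\partial_x(hw)=0,\qquad\partial_t\sigma+\partial_x(w\sigma+\rho_*'Z)=0 .
\end{equation}
With $\ell=\int_{-1}^1h\dd r-2$, we have
\begin{equation}\label{eq:flux}
\int_{-1}^1hw\dd r=-\frac\ell2\int_{-1}^1hw_0\dd r .
\end{equation}
So $\ell$ solves a linear homogeneous transport equation, and the condition $\ell=0$ propagates.

Take a smooth real solution with $\ell=0$ and $h>0$, and let $\Pi=\int_{-1}^r\rho_*'Z$. By \eqref{eq:iso}, $b=\partial_tw+w\partial_xw+\partial_x\Pi$ is independent of $r$. Multiplying by $h$ and integrating gives
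\[
2\int b\dd x=\frac{\mathrm d}{\mathrm dt}\iint hw+\iint\partial_rZ\,\partial_x\Pi=0 .
\]
Here the first term vanishes by \eqref{eq:flux}, and the second after integration by parts in $r$, since $Z=\pm1$ at $r=\pm1$. Hence $b=-\partial_xP$ for a periodic $P(t,x)$. By the chain rule,
\[
(\varrho,u,v,p)(t,x,Z)=\big(\rho_*(r),\ w,\ \partial_tZ+w\partial_xZ,\ P+\Pi-\rho_*(r)Z\big)
\]
defines a solution of (EB$_0$). The steady state \eqref{eq:profile} corresponds to $(h,\sigma)=(1,U_*')$.

\subsubsection*{Step 2: The linearized operator}
Let $\mathcal O\subset\mathbb C$ be an open rectangle containing $[-1,1]$ and symmetric about the real axis. Take it so thin that $U_*$ is holomorphic near $\overline{\mathcal O}$ and $|\Im U_*|<\frac12\Im c_0$ there. Let $B$ be the Banach algebra of functions continuous on $\overline{\mathcal O}$ and holomorphic inside. For $\Theta=(h-1,\sigma-U_*')$ with values in $B^2$, \eqref{eq:iso} reads
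\[
\partial_t\Theta+\mathcal A\,\partial_x\Theta+\partial_x\mathcal N(\Theta)=0 .
\]
Here $\mathcal N$ is a sum of bounded quadratic and cubic maps, and
\[
\mathcal A(\dot h,\dot\sigma)=\big(U_*\dot h+\dot w,\ U_*\dot\sigma+U_*'\dot w+\rho_*'\dot Z\big),
\]
where $\dot w,\dot Z$ are the linearizations of $w,Z$. By \eqref{eq:flux}, $\int_{-1}^1(U_*\dot h+\dot w)$ is a fixed real multiple of $\int_{-1}^1\dot h$. This relation and $\dot w'=\dot\sigma$ determine $\dot w$. It also shows that an eigenvector with non-real eigenvalue has $\int_{-1}^1\dot h=0$. Every eigenvector has $\dot h\ne0$, as otherwise $\dot w=\dot\sigma=0$.

The solution $\varphi$ extends holomorphically to a neighborhood of $\overline{\mathcal O}$. Set
\[
\dot Z=\frac\varphi{U_*-c_0},\qquad\dot h=\dot Z',\qquad\dot w=-(U_*-c_0)\dot h,\qquad\dot\sigma=\dot w' .
\]
Since \eqref{eq:TG} reads $((U_*-c_0)^2\dot Z')'=\rho_*'\dot Z$, this is an eigenvector of $\mathcal A$ with eigenvalue $c_0$.

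Integration is compact on $B$, so $\mathcal A-U_*$ is compact. The largest imaginary part $\gamma_0\ge\Im c_0$ in the spectrum of $\mathcal A$ is therefore attained at an eigenvalue $c$, with an eigenvector $\Theta_{\rm e}$. The spectrum is symmetric under conjugation. Hence, for every $\gamma_1>\gamma_0$,
\[
\|\e^{-ijt\mathcal A}\|\le C\e^{\gamma_1|j|t},\qquad j\in\Z,\ t\ge0 .
\]

\subsubsection*{Step 3: Analytic solutions}
Let $\gamma>\gamma_1>\gamma_0$ and $T>0$. For $\Theta=\sum_j\widehat\Theta_j(t)\e^{ijx}$, define the algebra norm
\[
|\Theta|_T=\sum_{j\in\Z}\ \sup_{0\le t\le T}\e^{|j|(1+\gamma(T-t))}\|\widehat\Theta_j(t)\|_{B^2}.
\]
Since $|j|\int_0^\infty\e^{-(\gamma-\gamma_1)|j|\tau}\dd\tau=(\gamma-\gamma_1)^{-1}$ for $j\neq0$, the Duhamel operator $f\mapsto\int_0^t\e^{-(t-\tau)\mathcal A\partial_x}\partial_xf\dd\tau$ is bounded for this norm, uniformly in $T$. Take
\[
\Theta_{\rm lin}=\delta\Re\big(\e^{i(x-ct)}\Theta_{\rm e}\big),\qquad\delta=\theta\e^{-(2\gamma-\gamma_0)T},
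\]
where the real part is taken for real $r$ and extended holomorphically. Then $|\Theta_{\rm lin}|_T\le C\theta\e^{-(\gamma-\gamma_0)T}$. For $\theta>0$ small, independently of $T$, the contraction principle gives a solution on $[0,T]$ with the same data as $\Theta_{\rm lin}$ and
\[
|\Theta-\Theta_{\rm lin}|_T\le C\theta^2\e^{-2(\gamma-\gamma_0)T}.
\]
It is smooth and real for real $r$, with $\ell=0$ and $h\ge1/2$. Since $\delta\e^{\gamma_0T}=\theta\e^{-2(\gamma-\gamma_0)T}$, after fixing $\theta$ small enough we have
\begin{equation}\label{eq:Zlow}
\|\widehat Z_1(T)\|_{\Ld^1(-1,1)}\gtrsim\e^{-2(\gamma-\gamma_0)T}.
\end{equation}

\subsubsection*{Step 4: Conclusion}
Choose $\gamma$ so that $2(\gamma-\gamma_0)(s+2)/\gamma_0=a/2$, and let $T=(s+2)\gamma_0^{-1}\log n$. Then $\delta\le n^{-s-2}$. The function $\Theta(nt,nx)$ solves \eqref{eq:iso} up to $t_n=T/n$, and Step 1 turns it into a solution $(\varrho_n,u_n,v_n)$ of (EB$_0$). Initially, $(\varrho_n,u_n)$ is within $O(1/n)$ of $(\rho_*,U_*)$ in $C^{s+1}$, so $v_n=O(1/n)$ in $C^s$. At time $t_n$, the layer-cake formula and \eqref{eq:Zlow} give
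\[
\big\|\varrho_n(\cdot+\tfrac\pi n,\cdot)-\varrho_n\big\|_{\Ld^1}=\iint|\rho_*'(r)|\,\big|Z(T,x+\pi,r)-Z(T,x,r)\big|\dd x\dd r\gtrsim n^{-a/2}.
\]
The left-hand side is at most $Cn^{-a}\|\varrho_n(t_n)\|_{\H^a}$. Hence $\|\varrho_n(t_n)\|_{\H^a}\to\infty$.

Finally let $J=1/4$. As $\beta$ does not depend on $J$, the profiles \eqref{eq:profile} with parameters $J_l\uparrow1/4$ and a common value of $\rho_*(0)$ converge in $\H^s$ to the one with $J=1/4$. For each $l$, choose one of the solutions above whose data are within $1/l$ of the $l$-th profile, and whose density has $\H^a$ norm larger than $l$ at a time smaller than $1/l$. This gives (ii) for (EB$_0$). The same choice among the solutions of Section \ref{sec:fail}, with $\eps<1/l$, gives the last assertion. Theorem \ref{thm:sharp} is proved.\qed

\end{document}
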